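\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,times}
\let\hat\widehat
\let\tilde\widetilde
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{center}
{\bf\Large Minimax Rates for the Private Release\\[4pt] of a Multivariate Distribution Function}\\[12pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}
A private data release mechanism replaces a sample of $n$ points in $[0,1]^r$ by a synthetic database. Wasserman and Zhou (2010) showed that, for densities bounded by $e^B$, the exponential mechanism does this with $\alpha$-differential privacy and Kolmogorov--Smirnov error $O_P((B/(n\alpha))^{1/3})$. We find the minimax error in every fixed dimension. Whenever it is below a constant, it is of order
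$$
\frac1{\sqrt n}+\frac{B+\log^{r+1}(n\alpha)}{n\alpha}.
$$
We also find the minimax rate for every $L_q$ distance between distribution functions, under pure and approximate privacy, and the optimal error of private orthogonal range counting. For $r\ge2$, the exponent $r+1$ improves both the earlier upper bound and the earlier lower bound. The upper bound comes from an exponential mechanism whose accuracy is governed by a Gaussian width. The lower bound combines a tree argument with the discrete Hilbert transform.
\end{quote}

\section{Introduction}

A sanitized database is useful when its empirical distribution is close to the distribution that generated the confidential data. Wasserman and Zhou (2010) proposed comparing differentially private mechanisms by the rate at which this distance tends to zero. Their main result bounds the error of the exponential mechanism of McSherry and Talwar (2007) by means of a small ball probability. In Kolmogorov--Smirnov (KS) distance it gives the rate $n^{-1/3}$ (their Theorems 5.3 and 5.4). They asked whether this can be improved, what the lower bounds are, and when the sanitized data can match the rate of the original data.

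Most later progress concerns the closely related problem of counting the points of a database that fall in axis-parallel boxes, on a grid with $D$ points per axis. Tree and wavelet mechanisms (Dwork et al., 2010; Chan et al., 2011; Xiao et al., 2011) have maximum error polylogarithmic in $D$. The bound is usually quoted as $(\log D)^{1.5r+1}/\alpha$, and Bernstein's inequality lowers the exponent to $(3r+1)/2$. Dwork et al.\ (2015) showed that a very fine grid can be coarsened at an additive cost of $(\log D)/\alpha$. These results already give the KS rate $n^{-1/2}$ when $\alpha$ and the density bound are fixed. What they leave open is the size of the error due to privacy.

On the other side, discrepancy theory gives the lower bound $(\log D)^{r-1}/\alpha$ (Muthukrishnan and Nikolov, 2012; Matou\v{s}ek et al., 2020), and factorization norms lead to the exponent $r$ for large databases (Edmonds et al., 2020). See Pagh and Sejer (2026) for a recent discussion of range counting. The case $r=1$, known as continual counting, was settled by Bairaktari, Dahl and Larsen (2026) and by Harrison and Leeman (2026): the exponent is $2$. The second paper also treats mean squared error and all regimes of approximate privacy. Our lower bound builds on these two papers. To our knowledge, the exponent was not known for any $r\ge2$.

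In this paper we close the gap in every dimension, both for random samples and for fixed databases. Two limitations should be kept in mind. Our constants depend on $r$, and we make no claims about running time.

Section 2 gives the definitions and Section 3 states the minimax rates. Section 4 describes the mechanism, and Section 5 gives the inequality behind the lower bounds. Section 6 lists open questions. The proofs are collected in Section 7.

\subsection{Summary of Results}

The first table concerns the KS distance between the true distribution function and that of the released data, when the density is at most $e^B$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||l|}\hline
Wasserman and Zhou (2010) & minimax rate (Theorem \ref{thm:ks})\\ \hline
$(B/(n\alpha))^{1/3}$ & $n^{-1/2}+(B+\log^{r+1}(n\alpha))/(n\alpha)$\\ \hline
\end{tabular}
\end{center}

The second table concerns range counting in a large database in dimension $r\ge2$. Each entry is the power of $\log D$ in the expected maximum error.

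\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l||c|c||c|}\hline
Privacy & earlier lower & earlier upper & optimal (Theorem \ref{thm:grid})\\ \hline
pure & $r$ & $(3r+1)/2$ & $r+1$\\
approximate, small fixed $\delta$ & $r$ & $r+1/2$ & $r+1/2$\\ \hline
\end{tabular}
\end{center}

For the $L_q$ distance with $q<\infty$ fixed, both optimal exponents drop by $1/2$. Our bounds are uniform in $q$ and $\delta$, so they also describe the transitions between these cases.

\section{Differential Privacy}

Let $\X=[0,1]^r$. A mechanism $Q_n(\cdot|x)$ takes a database $x\in\X^n$ and returns a random database $Z\in\X^k$, where $k$ is chosen by the designer. We write $x\sim x'$ if $x$ and $x'$ differ in at most one entry.

\begin{definition}
Let $\alpha>0$ and $\delta\ge0$. The mechanism $Q_n$ is $(\alpha,\delta)$-differentially private if
$Q_n(A|x')\le e^\alpha Q_n(A|x)+\delta$ for all $x\sim x'$ and all measurable $A$. The case $\delta=0$ is called pure privacy, or $\alpha$-differential privacy.
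\end{definition}

We use two standard facts (Dwork and Roth, 2014). Processing the output preserves privacy. Running pure mechanisms in succession, each chosen in light of the earlier outputs, adds their parameters $\alpha$. We also need the following form of group privacy.

\begin{lemma}\label{lem:group}
Let $Z,Z'$ be the outputs of an $(\alpha,\delta)$-differentially private mechanism on random databases $X,X'$. Suppose that $X$ and $X'$ can be coupled so that the expected number of entries in which they differ is at most $m$. Then, for every $g>0$ and every measurable $A$,
$$
\P(Z'\in A)\le e^{\alpha g}\{\P(Z\in A)+g\delta\}+m/g .
$$
The term $m/g$ can be omitted if $X$ and $X'$ never differ in more than $g$ entries.
\end{lemma}

Throughout, the constants implied by $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $r$. We write $[N]=\{0,\ldots,N-1\}$ and $a\wedge b=\min(a,b)$, and $\av$ denotes a uniform average. For a function on $\X$ or on a finite set, $\|f\|_q=(\av|f|^q)^{1/q}$ and $\|f\|_\infty=\sup|f|$. The Euclidean norm is $|\cdot|$. Inequalities between vectors are coordinatewise.

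\section{Minimax Rates}

Let $X=(X_1,\ldots,X_n)$ be an iid sample from a distribution $P$ with distribution function (cdf) $F$. Let $\hat F_X$ and $\hat F_Z$ be the empirical cdfs of $X$ and $Z$. The KS distance is $\|F-\hat F_Z\|_\infty$.

\begin{definition}
The minimax risk over a class $\cP$ is
$$
R_q(\cP)=\inf_{Q_n}\sup_{P\in\cP}\E\|F-\hat F_Z\|_q ,
$$
where the infimum is over all $k$ and all $(\alpha,\delta)$-differentially private mechanisms. For fixed databases on the grid $\X_D=\{0,1/D,\ldots,(D-1)/D\}^r$, the minimax risk is
$$
R_q^*(D)=\inf_{Q_n}\max_{x\in\X_D^n}\E\|\hat F_x-\hat F_Z\|_q .
$$
\end{definition}

\subsection{The KS Distance}

Let $\cP_B$ be the class of distributions on $\X$ with a density bounded by $e^B$. This is the assumption of Theorem 5.4 of Wasserman and Zhou (2010).

\begin{theorem}\label{thm:ks}
Let $\delta=0$. For all $r\ge1$, $n\ge1$, $\alpha>0$ and $B\ge1$,
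$$
R_\infty(\cP_B)\asymp\min\left\{1,\ \frac1{\sqrt n}+\frac{B+\log^{r+1}(e+n\alpha)}{n\alpha}\right\}.
$$
The upper bound is attained with $k=n$.
\end{theorem}

Let $\alpha$ and $B$ vary with $n$. The theorem shows that the sanitized data can keep the rate $n^{-1/2}$ if and only if $\alpha\sqrt n/(B+\log^{r+1}n)$ stays bounded away from zero. For the KS distance, this answers the first question in the conclusion of Wasserman and Zhou (2010).

\subsection{Other Distances and Approximate Privacy}

Put $\eta=\alpha+\delta$ and $\ell=\log(e+\alpha/\delta)$, with $\ell=\infty$ when $\delta=0$. For $L\ge1$ define
$$
\Psi_q(L)=\frac{L^r\sqrt{(q\wedge L)(\ell\wedge L)}}{n\eta}.
$$
Let $\cP_{\rm Lip}\subset\cP_1$ be the class of distributions whose density is 1-Lipschitz and at most 2.

\begin{theorem}\label{thm:lq}
For all $n\ge1$, $0<\alpha\le1$, $0\le\delta\le1$ and $1\le q\le\infty$,
$$
R_q(\cP_{\rm Lip})\asymp R_q(\cP_1)\asymp
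\min\left\{1,\ \frac1{\sqrt n}+\Psi_q\bigl(\log(e+n\eta)\bigr)\right\}.
$$
\end{theorem}

Thus a Lipschitz assumption on the density does not reduce the cost of privacy.

\subsection{Fixed Databases}

The number of points in a box is a signed sum of at most $2^r$ values of $n\hat F_x$. Hence $nR^*_\infty(D)$ is, up to constants, the optimal error of private orthogonal range counting. There is no sampling error here, so the privacy term determines the rate even when $\alpha$ is fixed.

\begin{theorem}\label{thm:grid}
There is a constant $C=C(r)$ such that the following holds whenever $0<\alpha\le1$, $0\le\delta\le\alpha/C$ and $D\wedge n\alpha\ge C$.
\begin{enumerate}
\item If $\delta=0$, then
$\displaystyle R_\infty^*(D)\asymp\min\left\{1,\ \frac{\log D+\log^{r+1}(D\wedge n\alpha)}{n\alpha}\right\}$.
\item If $D\le n\alpha$, then $R_q^*(D)\asymp\Psi_q(\log D)$ for all $1\le q\le\infty$.
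\end{enumerate}
\end{theorem}

For $r=1$, the cases $q=\infty$ and $q=2$ of part 2 correspond to the continual counting results cited in the introduction. For $r=q=1$, the loss is the Wasserstein distance. Taking $\delta=0$ and $D=\lfloor n\alpha\rfloor$ shows that the rate $\log^{3/2}(n\alpha)/(n\alpha)$ obtained by Boedihardjo, Strohmer and Vershynin (2024) for synthetic data on $[0,1]$ is optimal.

\section{An Exponential Mechanism}

Let $T$ be a bounded, nonconstant statistic with values in $\R^d$. Let $K$ be the closed convex hull of $\{T(x)-T(x'):x\sim x'\}$. This set is symmetric. Define
$$
h_K(u)=\max_{w\in K}\langle u,w\rangle,\qquad
\|w\|_K=\inf\{t\ge0:w\in tK\},\qquad
\omega=\E h_K(V),
$$
where $V\sim N(0,I_d)$ and $\inf\emptyset=\infty$. Thus $\omega$ is the Gaussian width of $K$. Put $\sigma=4\omega/\alpha$ and
\begin{equation}\label{eq:score}
\xi(z)=\inf_{w\in\R^d}\left\{\frac{|z-w|^2}{2\sigma^2}+\alpha\|w\|_K\right\}.
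\end{equation}
The first term alone would give Gaussian noise. The second alone would give the $K$-norm mechanism of Hardt and Talwar (2010). Related envelopes have been used to enforce pure privacy by Borgs et al.\ (2018) and Fitzsimons (2026). The point of the next theorem is that, with our choice of $\sigma$, the envelope costs only a factor of two in the moment generating function.

\begin{theorem}\label{thm:exp}
Draw $Y$ from the density proportional to $\exp\{-\xi(y-T(x))\}$. Then $Y$ is $\alpha$-differentially private, and
$$
\E\exp\langle u,Y-T(x)\rangle\le2\exp(\sigma^2|u|^2/2)
\qquad\text{whenever }h_K(u)\le\alpha/4 .
$$
\end{theorem}

We apply this to the vector of counts in dyadic boxes and release the database that best fits the noisy counts. On a very fine grid we first merge cells privately, following the strategy of Dwork et al.\ (2015).

\begin{theorem}\label{thm:upper}
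The following bounds are attained with $k=n$.
\begin{enumerate}
\item Let $D\ge3$, and suppose that $\delta=0$ or that $\alpha,\delta\le1$. Then $R_q^*(D)\lesssim\Psi_q(\log D)$ for all $1\le q\le\infty$.
\item Let $\delta=0$ and $D\ge D_0:=\lceil e+n\alpha\rceil$. Then
$R_\infty^*(D)\lesssim(\log D+\log^{r+1}D_0)/(n\alpha)$.
\end{enumerate}
\end{theorem}

\section{Lower Bounds}

Let $N=4^J$ and $G=[N]^r$. Adding $m$ observations at $v\in G$ adds $ma_v$ to the cumulative counts, where $a_v(u)=\one(u\ge v)$. The error of a private mechanism has to conceal each of these shifts. The next theorem says how large such an error must be.

\begin{theorem}\label{thm:shift}
There is a constant $c_0=c_0(r)\in(0,1)$ with the following property. Let $m>0$ and $1\le s\le c_0J$. Let $W$ be a random element of $\R^G$ such that
\begin{equation}\label{eq:hide}
\P(W+ma_v\in A)\le e^s\,\P(W\in A)+c_0
\end{equation}
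for all $v\in G$ and all Borel sets $A$. Then, for all $1\le q\le\infty$,
$$
\E\|W\|_q\ge c_0\,m\,J^r\sqrt{(q\wedge J)/s}.
$$
\end{theorem}

In the first coordinate, the proof follows the four-ary tree argument of Harrison and Leeman (2026), which builds on Bairaktari, Dahl and Larsen (2026) and on the tree decoder of Ghazi et al.\ (2023). One compares the two quarters of an interval on either side of a suspected shift, controls these comparisons by a telescoping sum, and adds them along a path to form a martingale.

We add two ingredients. First, we clip the comparisons and apply a discrete Hilbert transform in the other $r-1$ coordinates. This transform, familiar from the study of triangular truncation (Kwapie\'n and Pe{\l}czy\'nski, 1970), does not increase the mean square of the noise, yet it magnifies a shift by a factor of order $J^{r-1}$. Its kernel is positive on the shifted orthant, so the gain survives the clipping. Second, we compare quarters through a soft maximum that handles all $q$ at once.

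\section{Conclusion}

For data in $r$ dimensions, the cost of pure privacy in KS distance is $(B+\log^{r+1}(n\alpha))/(n\alpha)$. It is attained by exponential mechanisms followed by a fitting step, and the released database can be as large as the original one. We have not determined the exact rate of the particular exponential mechanism studied by Wasserman and Zhou, whose score is the KS distance itself. Some further questions remain.
\begin{enumerate}
\item How does the minimax risk behave when $r$ grows with $n$?
\item Can the optimal error be attained in time nearly linear in $n$?
\item What is the exact dependence on $B$ when $\delta>0$?
\end{enumerate}

\section{Proofs}

\subsection{Proof of Lemma \ref{lem:group}}

If $x$ and $x'$ differ in $j\le g$ entries, then $j$ applications of the definition give
$Q_n(A|x')\le e^{\alpha g}\{Q_n(A|x)+g\delta\}$. Average over the coupling. By Markov's inequality, more than $g$ entries differ with probability at most $m/g$. \qed

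\subsection{Proof of Theorem \ref{thm:exp}}

The function $\xi$ is finite and convex. The triangle inequality for $\|\cdot\|_K$ gives $|\xi(z+w)-\xi(z)|\le\alpha$ for $w\in K$. The normalizing constant $\int e^{-\xi}$ does not depend on $x$, and it is finite by the calculation below with $u=0$. Privacy follows.

Let $c_\sigma=(2\pi\sigma^2)^{d/2}$ and
$$
\Omega(t)=c_\sigma^{-1}\int\exp\{-\dist(z,tK)^2/(2\sigma^2)\}\,dz,\qquad t\ge0 .
$$
We claim that
\begin{equation}\label{eq:wills}
\Omega(t)\le e^{t\omega/\sigma}=e^{\alpha t/4}.
\end{equation}
This is a known inequality for the Wills functional (McMullen, 1991; Vitale, 1996; see also Mourtada, 2023), and we recall a short proof. The map $(z,t)\mapsto\dist(z,tK)^2$ is jointly convex. Marginals of log-concave functions are log-concave (Pr\'ekopa, 1973), so $\log\Omega$ is concave. Also $\Omega(0)=1$ and $\dist(z,\epsilon K)^2\ge|z|^2-2\epsilon h_K(z)$. Hence, for $0<\epsilon<t$,
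$$
\frac{\log\Omega(t)}t\le\frac{\log\Omega(\epsilon)}\epsilon
\le\frac1\epsilon\log\E e^{\epsilon h_K(V)/\sigma}.
$$
The right side tends to $\omega/\sigma$ as $\epsilon\to0$, which proves (\ref{eq:wills}).

Writing $e^{-\alpha\|w\|_K}=\int_0^\infty\alpha e^{-\alpha t}\one(w\in tK)\,dt$ in (\ref{eq:score}), we get
$$
e^{-\xi(z)}\le\int_0^\infty\alpha e^{-\alpha t}\exp\{-\dist(z,tK)^2/(2\sigma^2)\}\,dt .
$$
For $w\in tK$, completing the square gives
\begin{align*}
\langle u,z\rangle-\frac{|z-w|^2}{2\sigma^2}
&=\frac{\sigma^2|u|^2}2+\langle u,w\rangle-\frac{|z-\sigma^2u-w|^2}{2\sigma^2}\\
&\le\frac{\sigma^2|u|^2}2+th_K(u)-\frac{\dist(z-\sigma^2u,tK)^2}{2\sigma^2}.
\end{align*}
Therefore, if $h_K(u)\le\alpha/4$,
$$
\int e^{\langle u,z\rangle-\xi(z)}dz
\le c_\sigma e^{\sigma^2|u|^2/2}\int_0^\infty\alpha e^{-\alpha t+th_K(u)}\Omega(t)\,dt
\le2c_\sigma e^{\sigma^2|u|^2/2}.
$$
Finally, $\xi(z)\le|z|^2/(2\sigma^2)$, so $\int e^{-\xi}\ge c_\sigma$. \qed

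\subsection{Proof of Theorem \ref{thm:upper}}

Identify $\X_D$ with $[D]^r$. The cdf of a grid database is constant on grid cells, so all norms may be computed on the grid. It is enough to produce a private estimate $\tilde F$ of $\hat F_x$. Indeed, if $Z\in\X_D^n$ minimizes $\|\hat F_Z-\tilde F\|_q$, then, since $x$ is a candidate,
\begin{equation}\label{eq:project}
\|\hat F_Z-\hat F_x\|_q\le\min\{1,\ 2\|\tilde F-\hat F_x\|_q\}.
\end{equation}

(1) Put $L=\log D$. On the grid, $\|f\|_\infty\le D^{r/L}\|f\|_L=e^r\|f\|_L$. We may therefore assume that $q\le L$.

Let $T(x)$ list the numbers of points of $x$ in all products of $r$ dyadic subintervals of $[2^j]$, where $j=\lceil\log_2D\rceil$. Each point lies in $(j+1)^r$ of these boxes. Each set $\{v:v\le u\}$ is a disjoint union of at most $(j+1)^r$ of them. Hence there are vectors $b_u$ with
$$
n\hat F_x(u)=\langle b_u,T(x)\rangle,\qquad|b_u|\lesssim L^{r/2},\qquad h_K(b_u)\le1 .
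$$
The set $K$ is the convex hull of at most $D^{2r}$ vectors, each of length at most $\Delta_2:=\sqrt2(j+1)^{r/2}$. The usual bound for a maximum of Gaussian variables gives
$\omega\le\Delta_2\sqrt{2\log D^{2r}}\lesssim L^{(r+1)/2}$.

Draw $Y$ as in Theorem \ref{thm:exp}. Put $\tilde F(u)=\langle b_u,Y\rangle/n$ and $\zeta_u=n\{\tilde F(u)-\hat F_x(u)\}$. For a suitable constant $C'\ge4$, we have $\sigma|b_u|\le\nu:=C'L^{r+1/2}/\alpha$. The number $\lambda=\sqrt q/\nu$ is at most $\alpha/4$. Applying the theorem to $\pm\lambda b_u$ gives $\E e^{\lambda|\zeta_u|}\le4e^{q/2}$. Since $|\zeta|^q\le(q/(e\lambda))^qe^{\lambda|\zeta|}$, we obtain $\E|\zeta_u|^q\le4(\nu\sqrt q)^q$. Averaging over $u$ and using Jensen's inequality,
\begin{equation}\label{eq:pure}
\E\|\tilde F-\hat F_x\|_q\lesssim L^r\sqrt{qL}/(n\alpha).
\end{equation}

When $\delta>0$ we may instead draw $Y\sim N(T(x),\sigma_1^2I)$ with $\sigma_1=6\sqrt\ell\,\Delta_2/\eta$. To check privacy, let $x\sim x'$ and $\mu=|T(x)-T(x')|/\sigma_1\le\eta/(6\sqrt\ell)$. If $\delta>\alpha$, the total variation distance between the two outputs is at most $\mu\le\delta$. If $\delta\le\alpha$, then $\mu\le\alpha/(3\sqrt\ell)$. The log likelihood ratio is distributed as $\mu^2/2+\mu V_1$ with $V_1\sim N(0,1)$, so the additive privacy error is
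$$
\E\bigl(1-e^{\alpha-\mu^2/2-\mu V_1}\bigr)_+\le\E(\mu V_1-\alpha/2)_+
\le\mu e^{-\alpha^2/(8\mu^2)}\le\alpha e^{-\ell}\le\delta .
$$
Gaussian moments now give
\begin{equation}\label{eq:gauss}
\E\|\tilde F-\hat F_x\|_q\lesssim L^r\sqrt{q\ell}/(n\eta).
\end{equation}
If $\delta\le\alpha$, then $\eta\asymp\alpha$ and we use the better of (\ref{eq:pure}) and (\ref{eq:gauss}). If $\delta>\alpha$, then $\ell\le2$ and we use (\ref{eq:gauss}).

(2) Put $\epsilon=\alpha/(4r)$ and $\vartheta=4(\log D)/\epsilon$, and fix a coordinate axis. For $S\subset[D]$, call the maximal intervals of $[D]\setminus S$ the gaps of $S$. Let $c(I)$ be the number of observations whose chosen coordinate lies in $I$. Draw $S$ with probability proportional to
$$
D^{-2|S|}\exp\Bigl\{-\epsilon\sum_{I\text{ a gap of }S}(c(I)-\vartheta)_+\Bigr\}.
$$
Replacing one observation changes the sum by at most one, so this step is $2\epsilon$-differentially private.

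Call $S$ bad if some gap has count at least $2\vartheta$, or if $|S|>2n/\vartheta$. In the first case, insert a median point of that gap into $S$. Each of the two remaining pieces has at most half the count, so the sum falls by at least $\vartheta$. The weight is multiplied by at least $D^{-2}e^{\epsilon\vartheta}=D^2$.

In the second case, consider for each point of $S$ the gap created by deleting it. The counts of these gaps add up to at most $2n$, so one of them is below $\vartheta$. Deleting that point leaves the sum unchanged and multiplies the weight by $D^2$.

Thus each bad set differs in one element from a set that is at least $D^2$ times as likely. Any set arises in this way from at most $D$ bad sets. Hence $\P(S\text{ is bad})\le1/D$.

The gaps and the points of $S$ partition $[D]$ into consecutive blocks. If $S$ is not bad, there are at most $4n/\vartheta+1\le D_0$ blocks. Carry out this construction on all $r$ axes, at a total privacy cost of $\alpha/2$. If some axis has more than $D_0$ blocks, set $\tilde F=0$. Otherwise replace each observation by its vector of block indices in $[D_0]^r$ and apply (\ref{eq:pure}) with parameter $\alpha/2$ and $q=\log D_0$. Define $\tilde F(u)$ as the resulting estimate at the block indices of $u$. The whole procedure is $\alpha$-differentially private.

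If no set is bad, each block is a single point or has count below $2\vartheta$. Passing to blocks then changes each cumulative count by at most $2r\vartheta$. By (\ref{eq:project}),
$$
\E\|\hat F_Z-\hat F_x\|_\infty\lesssim\frac{\vartheta}n+\frac{\log^{r+1}D_0}{n\alpha}+\frac1D .
$$
Since $D\ge n\alpha$, this proves the claim. \qed

\subsection{Proof of Theorem \ref{thm:shift}}

The norms increase with $q$, so we may assume that $q\le J$. We take $c_0\le1/16$, so that $J\ge16$. Put
$$
\beta=q/2,\qquad\tau=4/\sqrt{qJ}\le1 .
$$
For $0\le j\le J$, divide $[N]$ into $4^j$ equal intervals, said to be of level $j$. An interval $I$ of level $j<J$ has quarters $I_0,I_1,I_2,I_3$, from left to right. A \emph{random interval} is obtained by choosing $j$ uniformly from $\{0,\ldots,J-1\}$ and then choosing an interval of level $j$ uniformly. For $f:[N]\to\R$ define
$$
M_I(f)=\frac1\beta\log\av_I e^{\beta\arsinh f},\qquad d_I(f)=M_{I_2}(f)-M_{I_0}(f).
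$$
Say that $I$ is \emph{good} for $f$ if $|d_I(f)|\le\tau$ and $\av_{I_2}|f|^q\le1$.

\begin{lemma}\label{lem:soft}
Let $f:[N]\to\R$.
\begin{enumerate}
\item For $0\le z\le1$ we have $0\le M_I(f+z)-M_I(f)\le z$. The difference is at least $z/125$ if $\av_I|f|^q\le1$.
\item A random interval fails to be good for $f$ with probability at most $13\|f\|_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\E_\pi$ denote the average over $I$ with weights proportional to $e^{\beta\arsinh(f+z)}$. Then
$$
\frac{d}{dz}M_I(f+z)=\E_\pi\{1+(f+z)^2\}^{-1/2}\in(0,1].
$$
Put $\Gamma=1+2|f+z|$. We have $\{1+(f+z)^2\}^{1/2}\le\Gamma$ and $\Gamma^{-1}\le e^{\arsinh(f+z)}\le\Gamma$. Two applications of Jensen's inequality show that the derivative is at least
$$
\E_\pi\Gamma^{-1}\ge(\E_\pi\Gamma^\beta)^{-1/\beta}
\ge\left(\frac{\av_I\Gamma^{2\beta}}{\av_I\Gamma^{-\beta}}\right)^{-1/\beta}
\ge(\av_I\Gamma^q)^{-3/q}.
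$$
If $\av_I|f|^q\le1$ and $0\le z\le1$, then $(\av_I\Gamma^q)^{1/q}\le5$, and the claim follows.

(2) We omit the argument $f$. By definition,
$$
e^{\beta M_I}=\tfrac12e^{\beta(M_{I_0}+M_{I_2})/2}\cosh(\beta d_I/2)
+\tfrac14e^{\beta M_{I_1}}+\tfrac14e^{\beta M_{I_3}} .
$$
Concavity of the logarithm gives
$$
\tfrac12\log\cosh(\beta d_I/2)\le\beta\Bigl(M_I-\tfrac14\sum_{i=0}^3M_{I_i}\Bigr).
$$
Average over the intervals of each level and sum over the levels. The right side telescopes, so for a random interval $I$,
$$
\frac J2\,\E\log\cosh(qd_I/4)\le\frac q2\bigl(M_{[N]}-\av\arsinh f\bigr)\le\frac{3q}2\|f\|_q .
$$
Here we used $M_{[N]}\le\log\bigl\|1+2|f|\bigr\|_q\le2\|f\|_q$ and $|\arsinh f|\le|f|$. Now $q\tau/4=\sqrt{q/J}\le1$, and $\log\cosh z\ge z^2/3$ on $[0,1]$. Markov's inequality gives $\P(|d_I|>\tau)\le9\|f\|_q$. It also gives
$\P(\av_{I_2}|f|^q>1)\le\min\{1,4\|f\|_q^q\}\le4\|f\|_q$.
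\end{proof}

\noindent\emph{Step 1: the Hilbert transform.}
For $j\in\mathbb Z$ let
$$
\chi(j)=\frac1{\pi(j+1/2)}=\frac1{2\pi}\int_0^{2\pi}\bigl(-{\rm i}e^{{\rm i}\theta/2}\bigr)e^{{\rm i}j\theta}\,d\theta .
$$
These are the Fourier coefficients of a function of modulus one, so convolution with $\chi$ is an isometry of $\ell_2(\mathbb Z)$. Taking tensor products and restricting to a box, we see that the matrix
$$
H(y,t)=\prod_{j=1}^{r-1}\chi(t_j-y_j),\qquad y,t\in[N]^{r-1},
$$
has Euclidean operator norm at most one. (For $r=1$ it is the $1\times1$ matrix $1$.) Moreover, $H(y,t)>0$ when $t\ge y$.

Put $\kappa=(\sum_{j=0}^{N-1}\chi(j))^{r-1}$ and $\kappa(t)=\sum_{y\le t}H(y,t)$. Then
\begin{equation}\label{eq:kappa}
\kappa\ge(J/3)^{r-1}\ge1,\qquad\sum_{t\ge y}H(y,t)\le\kappa,\qquad
\kappa(t)\le\kappa,\qquad\av_t\kappa(t)\ge2^{1-r}\kappa .
\end{equation}
The first bound holds because $\sum_{j=0}^{N-1}\chi(j)\ge(\log N)/\pi$. For the last, $\chi$ decreases on $[N]$, so its first $j$ terms make up at least a fraction $j/N$ of the sum.

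\medskip\noindent\emph{Step 2: normalization.}
Let $\gamma=2^{-r}/250$ and $\Lambda=1+2/\sqrt\gamma$. Choose $C_1=C_1(r)$ so large that
\begin{equation}\label{eq:C1}
2\exp\left(-\frac{\gamma^2C_1^2s}{512\Lambda^2}\right)\le\frac\gamma{32}e^{-s}\qquad\text{for all }s\ge1 .
\end{equation}
We take $c_0<\min\{\gamma/16,C_1^{-2}\}$, so that $\lambda:=C_1\sqrt{s/J}\le1$. Condition (\ref{eq:hide}) is unchanged when $W$ and $m$ are multiplied by the same positive number. We may therefore assume that
$$
m=\lambda\tau/\kappa\le\tau\le1 .
$$
Then $1/m=\kappa J\sqrt{q/s}/(4C_1)\gtrsim J^r\sqrt{q/s}$. After a further decrease of $c_0$, it suffices to prove that $\E\|W\|_q>2^{-r}/13$. Suppose, to the contrary, that
\begin{equation}\label{eq:contra}
\E\|W\|_q\le2^{-r}/13 .
\end{equation}

\noindent\emph{Step 3: the signal in one interval.}
Write points of $G$ as pairs in $[N]\times[N]^{r-1}$, and put $w_t=w(\cdot,t)$ for $w\in\R^G$. Let $\phi$ and $\psi$ be the maps that clip a real number to $[-2,2]$ and to $[-\Lambda,\Lambda]$, respectively. Define
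$$
U_{I,y}(w)=\sum_tH(y,t)\,\phi\bigl(d_I(w_t)/\tau\bigr).
$$
By Step 1, for all $w$ and $I$,
\begin{equation}\label{eq:U}
\av_yU_{I,y}(w)^2\le4 .
\end{equation}

Consider the effect of adding $ma_{(i,y)}$ to $w$. If $i\in I_3$, no value on $I_0$ or $I_2$ changes, and neither does $U_{I,y}$. If $i\in I_1$, no value on $I_0$ changes, while $w_t$ increases by $m\one(t\ge y)$ on all of $I_2$. In that case $U_{I,y}$ increases by
$$
\Delta_{I,y}(w)=\sum_{t\ge y}H(y,t)\left\{\phi\left(\frac{M_{I_2}(w_t+m)-M_{I_0}(w_t)}\tau\right)-\phi\left(\frac{d_I(w_t)}\tau\right)\right\},
$$
which does not depend on the choice of $i\in I_1$. By part 1 of Lemma \ref{lem:soft}, each term in braces lies in $[0,m/\tau]$. If $I$ is good for $w_t$, both arguments of $\phi$ lie in $[-2,2]$, and the term is at least $m/(125\tau)$. Hence
\begin{equation}\label{eq:Delta}
0\le\Delta_{I,y}(w)\le\lambda,\qquad
\av_y\Delta_{I,y}(w)\ge\frac\lambda{125\kappa}\av_t\bigl\{\kappa(t)\one(I\text{ is good for }w_t)\bigr\}.
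\end{equation}

Now let $I$ be a random interval and let $y,t$ be uniform, with $I,y,t,W$ independent. Since $\av_t\|W_t\|_q\le\|W\|_q$, part 2 of Lemma \ref{lem:soft} and (\ref{eq:contra}) show that $I$ fails to be good for $W_t$ with probability at most $2^{-r}$. Write $U=U_{I,y}(W)$ and $\Delta=\Delta_{I,y}(W)$. By (\ref{eq:kappa}) and (\ref{eq:Delta}),
$$
\E\Delta\ge\frac\lambda{125}(2^{1-r}-2^{-r})=2\gamma\lambda .
$$
By (\ref{eq:U}), $\P(|U|>\Lambda-1)\le\gamma$. The difference $\psi(U+\Delta)-\psi(U)$ lies in $[0,\lambda]$, and it equals $\Delta$ when $|U|\le\Lambda-1$. Therefore
\begin{equation}\label{eq:gain}
\E\{\psi(U+\Delta)-\psi(U)\}\ge\gamma\lambda .
\end{equation}

\noindent\emph{Step 4: adding along a path.}
For $i\in[N]$ let $I(j,i)$ be the interval of level $j$ that contains $i$. Set $\epsilon_j(i)=1$ if $i\in I(j,i)_1$, set $\epsilon_j(i)=-1$ if $i\in I(j,i)_3$, and set $\epsilon_j(i)=0$ otherwise. For $v=(i,y)$ define
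$$
S_v(w)=\sum_{j=0}^{J-1}\epsilon_j(i)\,\psi\bigl(U_{I(j,i),y}(w)\bigr),\qquad
A_v=\{w:|S_v(w)|\ge\gamma J\lambda/16\}.
$$
Let $v$ be uniform on $G$ and independent of $W$. The interval $I(j,i)$ is determined by the first $j$ base-4 digits of $i$, and $\epsilon_j(i)$ is a mean zero function of the next digit. Given $W$ and $y$, the terms of $S_v(W)$ are thus martingale differences bounded by $\Lambda$. Azuma's inequality and (\ref{eq:C1}) give
\begin{equation}\label{eq:null}
\P(W\in A_v)\le2\exp\left(-\frac{(\gamma J\lambda/16)^2}{2J\Lambda^2}\right)\le\frac\gamma{32}e^{-s}.
\end{equation}

Let $Y=S_v(W+ma_v)-S_v(W)$. By Step 3, only the levels with $\epsilon_j(i)=1$ contribute to $Y$, and each contributes a number in $[0,\lambda]$. Given $W$, $y$ and $I(j,i)$, the event $\epsilon_j(i)=1$ has probability $1/4$. So $0\le Y\le J\lambda$, and $\E Y\ge\gamma J\lambda/4$ by (\ref{eq:gain}). It follows that
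$$
\P(Y\ge\gamma J\lambda/8)\ge\gamma/8 .
$$
On this event, at least one of $W$ and $W+ma_v$ lies in $A_v$. Averaging (\ref{eq:hide}) over $v$ and using (\ref{eq:null}), we get
$$
\frac\gamma8\le\P(W+ma_v\in A_v)+\P(W\in A_v)\le(e^s+1)\frac\gamma{32}e^{-s}+c_0\le\frac\gamma{16}+c_0 .
$$
This contradicts $c_0<\gamma/16$. \qed

\subsection{Proofs of Theorems \ref{thm:ks}, \ref{thm:lq} and \ref{thm:grid}}

\emph{Upper bounds.}
The upper bounds in Theorem \ref{thm:grid} follow from Theorem \ref{thm:upper}. For the first of them, use part 1 of that theorem if $D<D_0$ and part 2 otherwise.

For $P\in\cP_B$, round each observation down to $\X_D$. The rounded data are an iid sample from a cdf within $re^B/D$ of $F$ in KS distance. Kiefer and Wolfowitz (1958) proved that there are $C,c>0$, depending only on $r$, such that $\P(\sqrt n\|\hat F_X-F\|_\infty>t)\le Ce^{-ct^2}$ for every cdf $F$ on $\R^r$ and all $n\ge1$ and $t>0$. Applying this to the rounded sample gives
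$$
R_q(\cP_B)\lesssim n^{-1/2}+e^B/D+R_q^*(D).
$$
For Theorem \ref{thm:ks}, take $D=\lceil e^B(e+n\alpha)\rceil$ and use part 2 of Theorem \ref{thm:upper}. For Theorem \ref{thm:lq}, take $D=\lceil e+n\eta\rceil$ and use part 1. The risk never exceeds one.

\medskip\noindent\emph{The logarithmic lower bound.}
We treat the two models together. In the sampling model, assume that $\alpha,\delta\le1$ and let $L=\log(e+n\eta)$. In the grid model, assume the hypotheses of Theorem \ref{thm:grid} and let $L=\log(D\wedge n\alpha)$. We show that, when $L$ exceeds a constant depending on $r$,
\begin{equation}\label{eq:loglower}
R_q(\cP_{\rm Lip})\gtrsim\Psi_q(L)\qquad\text{and}\qquad R_q^*(D)\gtrsim\Psi_q(L),
\end{equation}
respectively. Put $\ell'=\ell\wedge L$ and
$$
J=\left\lfloor\frac L{6r+6}\right\rfloor,\quad N=4^J,\quad c_1=\frac{c_0}{12r+12},\quad
g=\frac{c_1\ell'}\eta,\quad m=c_1g,\quad s=\max\{1,c_1\ell'\}.
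$$
In the grid model, round $g$ and then $m$ down to integers. There $\eta\le2$, and $\ell'$ is large when $C$ is large. So in both models
$$
m\asymp\ell'/\eta,\qquad m/g\le c_1,\qquad\alpha g\le s\le\min\{\ell',c_0J\}.
$$
Also $N^{2r+1}\le e^{L/2}$ and $n\eta\ge e^L/2$. Thus $gN^{2r+1}/n\le2Le^{-L/2}$, which is as small as we wish. Finally, if $\delta>0$, then $\ell'\le e^{\ell'/2}$ and $c_1\le1/2$ give
\begin{equation}\label{eq:deltaerr}
e^{\alpha g}g\delta\le c_1\frac\delta\eta\ell'e^{c_1\ell'}\le c_1\frac\delta\eta e^\ell\le3c_1 .
\end{equation}

Let $G=[N]^r$ and $v^*=(N,\ldots,N)$. We define an input and a target cdf $F_\theta$ for each $\theta\in[0,2g]^G$.

In the sampling model, put $h=1/(N+1)$. Fix a smooth probability density $b$ with compact support in $(0,1/2)^r$, and let $b_v(z)=h^{-r}b(z/h-v)$. The input is an iid sample from
$$
p_\theta=1+\frac1n\sum_{v\in G}\theta_v(b_v-b_{v^*}),
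$$
and $F_\theta$ is the cdf of $p_\theta$. Both $|p_\theta-1|$ and $|\nabla p_\theta|$ are $O(gN^{2r+1}/n)$, so $p_\theta$ is a density in the class $\cP_{\rm Lip}$.

In the grid model, put $h=\lfloor D/(N+1)\rfloor/D$ and restrict $\theta$ to integer vectors. Reserve $2g$ entries of the database for each $v\in G$, and set the first $\theta_v$ of them equal to $hv$. Set all remaining entries of the database equal to $hv^*$. This is possible because $2gN^r\le n$ and $N+1\le D$. Let $F_\theta$ be the empirical cdf of this database.

Let $e_v$ be the coordinate vectors of $\R^G$, and let $C_u=h(u+[1/2,1)^r)$ for $u\in G$. In both models the following hold.
\begin{enumerate}
\item The inputs for $\theta$ and $\theta+me_v$ can be coupled to differ in $m$ entries on average. In the sampling model, this is because the two densities are at total variation distance $m/n$.
\item On $C_u$, the function $n(F_{\theta+me_v}-F_\theta)$ equals $ma_v(u)$.
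\item The cubes $C_u$ are disjoint and have total volume at least $8^{-r}$.
\end{enumerate}

Fix a private mechanism, let $Z_\theta$ be its output, and define
$$
W^\theta(u)=n\av_{C_u}(\hat F_{Z_\theta}-F_\theta),\qquad u\in G .
$$
By property 3 and Jensen's inequality, $\|W^\theta\|_q\le8^rn\|\hat F_{Z_\theta}-F_\theta\|_q$. By property 2, the map that sends $Z_\theta$ to $W^\theta$ sends $Z_{\theta+me_v}$ to $W^{\theta+me_v}+ma_v$. Property 1, Lemma \ref{lem:group} and (\ref{eq:deltaerr}) therefore give, for $\theta\in(0,g]^G$,
$$
\P(W^{\theta+me_v}+ma_v\in A)\le e^s\,\P(W^\theta\in A)+4c_1 .
$$
Let $\Theta$ be uniform on $(0,g]^G$, or on its integer points in the grid model, and put $W=W^\Theta$. The laws of $\Theta$ and $\Theta+me_v$ are at total variation distance $m/g\le c_1$. Averaging the last display over $\Theta$ gives
$$
\P(W+ma_v\in A)\le e^s\,\P(W\in A)+5c_1 .
$$
Since $5c_1\le c_0$, Theorem \ref{thm:shift} applies. The maximum risk of the mechanism is at least
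$$
\frac{\E\|W\|_q}{8^rn}\gtrsim\frac mnJ^r\sqrt{\frac{q\wedge J}s}
\gtrsim\frac{\ell'}{n\eta}L^r\sqrt{\frac{q\wedge L}{\ell'}}=\Psi_q(L).
$$
This proves (\ref{eq:loglower}).

\medskip\noindent\emph{Two-point bounds.}
Compare the uniform density with $1+t(2z_1-1)$, where $0<t\le1/2$. Both lie in $\cP_{\rm Lip}$, and their cdfs are at $L_1$ distance $2^{1-r}t/6$. If the two output laws are within $1/2$ in total variation, the triangle inequality shows that the maximum risk is $\gtrsim t$ for every $q$.

This condition holds for $t=1/(2\sqrt n)$, because the $\chi^2$ divergence between the samples is $(1+t^2/3)^n-1<1$. It also holds for $t=\min\{1/2,1/(100n\eta)\}$, by Lemma \ref{lem:group} with $m=nt$ and $g=1/(10\eta)$. Hence, for all $\alpha>0$ and $\delta\ge0$,
\begin{equation}\label{eq:two}
R_q(\cP_{\rm Lip})\gtrsim\min\{1,\ n^{-1/2}+1/(n\eta)\}.
\end{equation}
This covers the case of bounded $L$. Together with (\ref{eq:loglower}), it completes the proof of Theorem \ref{thm:lq}.

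\medskip\noindent\emph{Packing bounds.}
The remaining terms come from the standard packing argument (Hardt and Talwar, 2010). Let $\delta=0$, $B\ge3$ and $D=\lfloor e^B\rfloor$. Put $t=\min\{1,\log(D/3)/(4n\alpha)\}$. For $j\in[D]$, let $P_j\in\cP_B$ have density
$$
1-t+tD\,\one\bigl(j/D\le z_1<(j+1)/D\bigr).
$$
Let $F_j$ be its cdf and let $\P_j$ be the law of the output under $P_j$. The $P_j$ are at mutual distance $t$, both in KS distance and in total variation. The events $A_j=\{\|\hat F_Z-F_j\|_\infty<t/2\}$ are therefore disjoint.

Suppose that the maximum risk is at most $t/8$. Markov's inequality and Lemma \ref{lem:group}, with $m=nt$ and $g=4nt$, give
$$
3/4\le\P_j(A_j)\le(D/3)\,\P_0(A_j)+1/4 .
$$
Summing over $j$ yields $D/2\le D/3$, which is false. Thus $R_\infty(\cP_B)\gtrsim\min\{1,B/(n\alpha)\}$. For $1\le B<3$, the same bound follows from (\ref{eq:two}).

Combining this with Theorem \ref{thm:lq} proves Theorem \ref{thm:ks} for $\alpha\le1$. For $\alpha>1$ we have $\log^{r+1}(e+n\alpha)/(n\alpha)\lesssim n^{-1/2}$, so the packing bound and (\ref{eq:two}) suffice.

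In the grid model, let $g=\min\{n,\lfloor\log(D/3)/\alpha\rfloor\}$. For $j\in[D]$, take the database whose first $g$ entries equal $(j/D,0,\ldots,0)$ and whose other entries equal $0$. Any two of these databases differ in $g$ entries and are at KS distance $t=g/n$. The same argument, with the last sentence of Lemma \ref{lem:group}, gives
$R_\infty^*(D)\gtrsim\min\{1,(\log D)/(n\alpha)\}$. With (\ref{eq:loglower}), this completes the proof of Theorem \ref{thm:grid}. \qed

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

Bairaktari, K., Dahl, M. E. and Larsen, K. G. (2026). The binary tree mechanism is optimal for differentially private continual counting. arXiv:2607.00876.

Boedihardjo, M., Strohmer, T. and Vershynin, R. (2024). Private measures, random walks, and synthetic data. \emph{Probability Theory and Related Fields} 189.

Borgs, C., Chayes, J., Smith, A. and Zadik, I. (2018). Private algorithms can always be extended. arXiv preprint.

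Chan, T.-H. H., Shi, E. and Song, D. (2011). Private and continual release of statistics. \emph{ACM Transactions on Information and System Security} 14.

Dwork, C., Naor, M., Pitassi, T. and Rothblum, G. (2010). Differential privacy under continual observation. \emph{STOC}.

Dwork, C., Naor, M., Reingold, O. and Rothblum, G. (2015). Pure differential privacy for rectangle queries via private partitions. \emph{ASIACRYPT}.

Dwork, C. and Roth, A. (2014). The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science} 9.

Edmonds, A., Nikolov, A. and Ullman, J. (2020). The power of factorization mechanisms in local and central differential privacy. \emph{STOC}.

Fitzsimons, J. (2026). Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418.

Ghazi, B., Kamath, P., Kumar, R., Manurangsi, P. and Wu, K. (2023). On differentially private counting on trees. \emph{ICALP}.

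Hardt, M. and Talwar, K. (2010). On the geometry of differential privacy. \emph{STOC}.

Harrison, C. and Leeman, E. (2026). Tight lower bounds for differentially private continual counting. arXiv:2609.17650.

Kiefer, J. and Wolfowitz, J. (1958). On the deviations of the empiric distribution function of vector chance variables. \emph{Transactions of the American Mathematical Society} 87.

Kwapie\'n, S. and Pe{\l}czy\'nski, A. (1970). The main triangle projection in matrix spaces and its applications. \emph{Studia Mathematica} 34.

Matou\v{s}ek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. \emph{International Mathematics Research Notices}.

McMullen, P. (1991). Inequalities between intrinsic volumes. \emph{Monatshefte f\"ur Mathematik} 111.

McSherry, F. and Talwar, K. (2007). Mechanism design via differential privacy. \emph{FOCS}.

Mourtada, J. (2023). Universal coding, intrinsic volumes, and metric complexity. arXiv preprint.

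Muthukrishnan, S. and Nikolov, A. (2012). Optimal private halfspace counting via discrepancy. \emph{STOC}.

Pagh, R. and Sejer, S. (2026). A fast Gaussian mechanism under continual observation, with applications. arXiv:2606.11760.

Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Scientiarum Mathematicarum} 34.

Vitale, R. A. (1996). The Wills functional and Gaussian processes. \emph{Annals of Probability} 24.

Wasserman, L. and Zhou, S. (2010). A statistical framework for differential privacy. \emph{Journal of the American Statistical Association} 105. arXiv:0811.2501.

Xiao, X., Wang, G. and Gehrke, J. (2011). Differential privacy via wavelet transforms. \emph{IEEE Transactions on Knowledge and Data Engineering} 23.

\endgroup
\end{document}
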